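\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\tu}{\tilde u}
\newcommand{\tg}{\tilde g}
\newcommand{\tf}{\tilde f}
\newcommand{\tA}{\widetilde A}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Global Schauder regularity for nonuniformly elliptic equations]
{Global Schauder regularity for nonuniformly elliptic equations in the optimal range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

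\subjclass[2020]{35B65, 35J62, 35J70, 49N60}
\keywords{Schauder theory, $(p,q)$-growth, boundary regularity, barriers, Lavrentiev phenomenon}

\begin{document}

\begin{abstract}
We consider scalar equations $-\dive A(x,Du)=f$ with $(p,q)$-growth and $\alpha$-H\"older coefficients. We prove that the Dirichlet problem with $C^{1,\alpha}$ domain and datum has a solution in $C^{1,\theta}(\overline\Omega)$ whenever
$q<p+\alpha\max\{1,\frac{p-1}{n-1}\}$. In the variational case, the same bound gives the interior gradient regularity of bounded local minimizers and excludes the Lavrentiev phenomenon. All three conclusions can fail under the opposite strict inequality. For every $p\ne n$, this range is larger than the range $q/p<1+\alpha/n$ of the known interior theory.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Schauder theory asserts that elliptic equations with H\"older coefficients have solutions with H\"older gradient. For uniformly elliptic quasilinear equations in divergence form this holds up to the boundary, by results of Giaquinta \& Giusti~\cite{GG} and Lieberman~\cite{L88}; see~\cite{An} for a recent treatment. The situation changes when the ratio between the largest and the smallest eigenvalue of the operator grows like a power $|Du|^{q-p}$, as in the $(p,q)$-growth problems of Marcellini~\cite{M91}. The examples in~\cite{Z,ELM,FMM} show that regularity then depends on a balance between $q-p$ and the H\"older exponent $\alpha$ of the coefficients.

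Such a balance was first exploited for problems which are uniformly elliptic once the coefficients are frozen, like the double phase integral~\cite{CM1,CM2,BCM,HO}. The general case was opened by De Filippis \& Mingione. In~\cite{DM23} they proved interior Schauder estimates, for minimizers and for equations, under bounds of the form $q/p\le1+c\,\alpha^2/n^2$. In~\cite{DM25} they reached, for minimizers, the condition
\begin{equation}\label{DMrange}
\frac qp<1+\frac\alpha n .
\end{equation}
The counterexamples of Balci, Diening \& Surnachev~\cite{BDS} match~\eqref{DMrange} at $p=n$, but not for other values of $p$. This leaves two questions: whether the theory extends to the boundary, and what the threshold is for a given $p$. We answer both for scalar problems, up to the case of equality in the threshold.

\medskip

Let $n\ge2$, $1<p\le q$, $\alpha\in(0,1]$, $\mu\in[0,1]$, and $\Lambda\ge1$. Given a bounded open set $\Omega\subset\R^n$, we study the problem
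\begin{equation}\label{dir}
\begin{cases}
-\dive A(x,Du)=f&\text{in }\Omega,\\
u=g&\text{on }\partial\Omega.
\end{cases}
\end{equation}
The field $A:\overline\Omega\times\R^n\to\R^n$ is continuous, is of class $C^1$ in $z\in\R^n\setminus\{0\}$, and satisfies
\begin{equation}\label{assA}
\begin{cases}
\partial_zA(x,z)\xi\cdot\xi\ge\Lambda^{-1}(\mu+|z|)^{p-2}|\xi|^2,\\[2pt]
|\partial_zA(x,z)|\le\Lambda\big((\mu+|z|)^{p-2}+(\mu+|z|)^{q-2}\big),\\[2pt]
|A(x,z)-A(y,z)|\le\Lambda|x-y|^\alpha(1+|z|)^{q-1},\qquad |A(x,0)|\le\Lambda,
\end{cases}
\end{equation}
for all $x,y\in\overline\Omega$, $z\ne0$, and $\xi\in\R^n$. The matrix $\partial_zA$ need not be symmetric. We speak of the \emph{variational case} when $A=\partial_zF$ for some $F$ with $F(x,0)=0$, and then write
\[
\F(v;\Omega):=\int_\Omega F(x,Dv)\,dx,\qquad \J(v;\Omega):=\F(v;\Omega)-\int_\Omega fv\,dx .
\]
A model example is $F(x,z)=|z|^p+\sum_ia_i(x)|z_i|^{q}$, with $q\ge2$ and $0\le a_i\in C^{0,\alpha}(\overline\Omega)$.

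\begin{theorem}[Global $C^{1,\theta}$-regularity]\label{main}
Assume~\eqref{assA} and
\begin{equation}\label{gap}
q<p+\alpha\max\Big\{1,\frac{p-1}{n-1}\Big\}.
\end{equation}
Let $\partial\Omega$ be of class $C^{1,\alpha}$, $f\in L^\infty(\Omega)$, and $g\in C^{1,\alpha}(\R^n)$. Then~\eqref{dir} has a weak solution $u\in C^{1,\theta}(\overline\Omega)$, with
\[
\|u\|_{C^{1,\theta}(\overline\Omega)}\le C,
\]
where $\theta\in(0,1)$ and $C$ depend only on $n,p,q,\alpha,\Lambda,\Omega$, $\|f\|_{L^\infty(\Omega)}$, and $\|g\|_{C^{1,\alpha}(\R^n)}$. It is the only weak solution in $g+W_0^{1,q}(\Omega)$. In the variational case, it is also the only minimizer of $\J(\cdot\,;\Omega)$ in $g+W_0^{1,1}(\Omega)$.
\end{theorem}

We know of no earlier boundary Schauder estimate under~\eqref{assA} alone with $q>p$ and $\alpha<1$, even for $g=0$. The closest results are the global higher integrability theorem of Koch~\cite{K} and the Lipschitz bounds of~\cite{BDMS,DP}, which concern systems with radial structure in convex domains with zero boundary values. Note that~\eqref{gap} is strictly weaker than~\eqref{DMrange} unless $p=n$, and that no variational structure is required.

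The proof is an induction on dyadic scales, written with a barrier whose shape we take from Antonini \& Cozzi~\cite{AC}. To obtain a Hopf lemma for mixed local-nonlocal operators in $C^{1,\alpha}$ domains, they use a barrier of the form $y_n+y_n^{1+\beta}-\delta|y'|^2$ with $\beta<\alpha$. The second derivative of the correction $y_n^{1+\beta}$ is more singular than the errors of size $y_n^{\alpha-1}$ produced by the boundary, and absorbs them. We reverse the signs and work with the profile
\[
\psi(t)=Mt-t^{1+\beta},
\]
together with a quadratic localizing term.

The computation in~\cite{AC} is pointwise and needs $A$ to be differentiable in $x$. We replace the second derivative of $\psi$ by the second difference $\psi(t)-\frac12\psi(2t)=(2^\beta-1)t^{1+\beta}$, and we pass from scale $2t$ to scale $t$ by an approximate maximum principle in sets of thickness~$t$. This principle is proved by Stampacchia's method~\cite{St} and uses only the lower ellipticity bound. That is why no additional power of the ellipticity ratio is lost.

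The barrier is used twice: first with $t$ measuring the distance from the boundary, and then with $t=|x-y|$. Comparing $u(y)-u(x)$ with a concave function of $|x-y|$ is the device of Ishii \& Lions~\cite{IL} for viscosity solutions. It becomes available in divergence form through the following observation. If $u(\cdot+2e)-u\le2k$, then the set $\{u(\cdot+e)-u>k\}$ is disjoint from its translate by $e$, and is therefore as thin as a strip of width $|e|$.

If $L$ is the Lipschitz constant of $u$, the induction runs at the scales $t$ where $t^\alpha L^{q-p}$ is small. It can be started when $u\in C^{0,\gamma}$ and $(1-\gamma)(q-p)<\alpha$, a condition familiar from the double phase case~\cite{BCM}. For $p\le n$ we take $\gamma=0$. For $p>n$ we show that solutions are H\"older continuous with every exponent below $\frac{p-n}{p-1}$, which is better than Morrey's exponent $1-\frac np$. This accounts for the two regimes in~\eqref{gap}.

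\medskip

Since $f$ is arbitrary in Theorem~\ref{main}, a penalization argument turns it into an approximation result.

\begin{corollary}[Absence of the Lavrentiev phenomenon]\label{lav}
In the variational case, let $A$, $\Omega$, and $g$ be as in Theorem~\ref{main}. For every $w\in g+W^{1,1}_0(\Omega)$ with $\F(w;\Omega)<\infty$, there are $v_j\in C^1(\overline\Omega)$, equal to $g$ on $\partial\Omega$, such that $v_j\rightharpoonup w$ in $W^{1,p}(\Omega)$ and $\F(v_j;\Omega)\to\F(w;\Omega)$.
\end{corollary}

For the double phase integral this is known when $q\le p+\alpha\max\{1,p/n\}$; see~\cite{ELM,BGS}. To our knowledge, the interval between this bound and the examples of~\cite{BDS}, which is nonempty for $p>n$, was open even for that model.

Our estimates are local. Together with Corollary~\ref{lav}, they also improve the interior theory.

\begin{theorem}[Interior regularity]\label{int}
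In the variational case, assume~\eqref{assA} and~\eqref{gap}, and let $f\in L^\infty(\Omega)$. If $u$ is a locally bounded local minimizer of $\J$ in $\Omega$, then $Du$ is locally H\"older continuous in $\Omega$. Moreover, if $B_{2r}(x_0)\Subset\Omega$ and $r\le1$, then $\|Du\|_{L^\infty(B_{r/4}(x_0))}$ is bounded in terms of $n,p,q,\alpha,\Lambda,r$, $\|f\|_{L^\infty(\Omega)}$, and $\|u\|_{L^\infty(B_{2r}(x_0))}$.
\end{theorem}

Local boundedness is automatic if $p\ge n$ or if~\eqref{DMrange} holds; see Remark~\ref{bdd}. Hence Theorem~\ref{int} extends the gradient H\"older continuity of~\cite{DM25} to the range~\eqref{gap}, and it needs no assumption on the Lavrentiev gap. For bounded minimizers, the dimension-free bound $q<p+\alpha$ was known to give higher integrability~\cite{DM20}. As far as we know, it gave gradient continuity only for special structures~\cite{CM2,HO,DDP}.

Finally, the range~\eqref{gap} is optimal. The construction behind the next statement is due to Balci, Diening \& Surnachev~\cite{BDS}. We include a short version adapted to our setting.

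\begin{proposition}\label{sharp}
Let $q>p+\alpha\max\{1,\frac{p-1}{n-1}\}$. There are a ball $\Omega$, a nonnegative $a\in C^{0,\alpha}(\overline\Omega)$, and a smooth $g$ such that, for $F(x,z)=|z|^p+a(x)|z|^q$, the minimizer of $\F(\cdot\,;\Omega)$ in $g+W_0^{1,1}(\Omega)$ is bounded but not locally Lipschitz in $\Omega$, and its energy is strictly below the infimum over Lipschitz competitors.
\end{proposition}

We do not settle the case of equality in~\eqref{gap}, and our method does not apply to systems.

\medskip

Section~\ref{sec:not} fixes the notation and recalls the results we quote. Section~\ref{sec:thin} contains the maximum principle in thin sets. Theorem~\ref{main}, Corollary~\ref{lav}, Theorem~\ref{int}, and Proposition~\ref{sharp} are proved in Sections~\ref{sec:main}--\ref{sec:sharp}, in this order. Two routine lemmas are deferred to Appendices~\ref{app:inf} and~\ref{app:trunc}.

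\section{Notation and definitions}\label{sec:not}

\noindent
We gather here the conventions and the standard facts used below.

\begin{itemize}
\item We write $x=(x',x_n)$. Balls without a specified center are centered at the origin, and $\Lip(u;E)$ is the Lipschitz constant of $u$ on $E$. The letter $C$ stands for constants depending on the quantities listed in the statement being proved. We use~\eqref{assA} through the following standard consequences:
\begin{gather}
|A(x,z)|\le C(1+|z|)^{q-1},\label{growth}\\
\big(A(x,z)-A(x,\zeta)\big)\cdot(z-\zeta)\ge C^{-1}(\mu+|z|+|\zeta|)^{p-2}|z-\zeta|^2,\label{mono}\\
A(x,z)\cdot(z-\zeta)\ge C^{-1}|z-\zeta|^p-C_M\qquad\text{if }|\zeta|\le M.\label{coer}
\end{gather}
In the variational case, $F$ is strictly convex in $z$ and $C^{-1}|z|^p-C\le F(x,z)\le C(1+|z|)^q$.

\item A function $u\in W^{1,1}(\Omega)$ is a \emph{weak solution} if $A(\cdot,Du)\in L^1(\Omega)$ and the equation holds in the sense of distributions. If $u$ is Lipschitz, then $A(\cdot,Du)$ is bounded and every $W_0^{1,1}$ function is an admissible test function. A \emph{local minimizer} of $\J$ is a function $u\in W^{1,1}_{\rm loc}(\Omega)$ which, for every ball $B\Subset\Omega$, has $\F(u;B)<\infty$ and minimizes $\J(\cdot\,;B)$ in $u+W_0^{1,1}(B)$.

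\item We quote the uniformly elliptic theory in the following form. Suppose that~\eqref{assA} holds with $q=p$, that $f\in L^\infty(\Omega)$, and that $u\in W^{1,p}(\Omega)\cap L^\infty(\Omega)$ is a weak solution. Then $Du$ is locally H\"older continuous~\cite[Theorem~1.7]{L91}. If moreover $\partial\Omega$ and $g$ are of class $C^{1,\alpha}$ and $u-g\in W_0^{1,p}(\Omega)$, then $u\in C^{1,\theta}(\overline\Omega)$, with $\theta$ and the norm controlled by $n,p,\alpha,\Lambda,\Omega$, $\|f\|_{L^\infty}$, $\|g\|_{C^{1,\alpha}}$, and $\|u\|_{L^\infty}$~\cite[Theorem~1]{L88}.

\item Let $v$ be integrable on a set of finite measure, and put $V(k):=|\{v>k\}|$. For $s,N>0$,
\begin{equation}\label{stamp}
\int(v-k)_+\le N\,V(k)^{1+s}\ \text{ for all }k\ge k_0
\quad\Longrightarrow\quad v\le k_0+\tfrac{1+s}{s}\,N\,V(k_0)^s .
\end{equation}
Indeed, $I(k):=\int(v-k)_+$ satisfies $I'=-V$ a.e. Hence, as long as $I>0$, the derivative of $I^{s/(1+s)}$ is at most $-\frac s{1+s}N^{-1/(1+s)}$.
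\end{itemize}

\section{A maximum principle in thin sets}\label{sec:thin}

\noindent
The next lemma replaces the comparison principle in our barrier arguments. Its constant does not depend on any upper bound for $X$.

\begin{lemma}\label{thin}
Let $m\ge2$, $\vartheta\in(0,1)$, $c_0,\omega>0$, and $e\in\R^n\setminus\{0\}$. Let $W$ be an open subset of a ball of radius $1$. Let $w$ be Lipschitz on $\overline W$, with $w\le0$ on $\partial W$, and suppose that the set $\{x\in W:w(x)>0\}$ is disjoint from its translate by $e$. Let $X,Y:W\to\R^n$ be bounded, measurable, and such that
\begin{enumerate}
\item[(i)] $X\cdot Dw\ge c_0|Dw|^m$ a.e.\ in $W$;
\item[(ii)] $|Y(x)-Y(y)|\le\omega$ whenever $x,y\in W$ and $|x-y|\le|e|$;
\item[(iii)] $-\dive(X+Y)\le\omega/|e|$ in $W$, in the sense of distributions.
\end{enumerate}
Then $w\le C\,\omega^{\frac1{m-1}}|e|^{1-\vartheta}$ in $W$, with $C$ depending only on $n,m,\vartheta,c_0$.
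\end{lemma}

\begin{proof}
Put $t:=|e|$. For $k\ge0$, let $\phi:=(w-k)_+$, extended by zero to a Lipschitz function on $\R^n$, and let $V:=|\{\phi>0\}|$. If $\phi(x)>0$, then $\phi(x+e)=0$. Thus $\phi\le|\phi(\cdot+e)-\phi|$ everywhere, and
\begin{equation}\label{poinc}
\int\phi\le t\int|D\phi|.
\end{equation}

Take a smooth partition of unity $\{\zeta_i\}$ of $\R^n$ whose supports have diameter at most $t$ and which satisfies $\sum_i|D\zeta_i|\le C/t$. For each support that meets $W$, choose a point $x_i$ in the intersection. As $\int D(\zeta_i\phi)=0$, assumption~(ii) and~\eqref{poinc} give
\[
\Big|\int_W Y\cdot D\phi\Big|=\Big|\sum_i\int_W\big(Y-Y(x_i)\big)\cdot D(\zeta_i\phi)\Big|
\le\omega\int\Big(|D\phi|+\frac Ct\phi\Big)\le C\omega\int|D\phi|.
\]
Testing~(iii) with $\phi$, and using~(i) and~\eqref{poinc}, we deduce that $\int|D\phi|^m\le C\omega\int|D\phi|$. By H\"older's inequality,
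\[
\int|D\phi|\le C\omega^{\frac1{m-1}}V .
\]
The Sobolev inequality gives $\int\phi\le CV^{1/n}\int|D\phi|$. A geometric mean of this and~\eqref{poinc} yields
\[
\int\phi\le Ct^{1-\vartheta}V^{\vartheta/n}\int|D\phi|\le C\omega^{\frac1{m-1}}t^{1-\vartheta}V^{1+\vartheta/n}.
\]
Since $V\le|B_1|$, the claim follows from~\eqref{stamp}.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:main}

\noindent
The first step reduces the theorem to an a priori Lipschitz bound, which the other five steps establish.

\subsection*{Step 1: Reduction to an a priori estimate}

We need two auxiliary facts, which hold without~\eqref{gap} and are proved in the appendices.

\begin{lemma}\label{linf}
Assume~\eqref{assA}. Let $g$ be Lipschitz, and let $u\in g+W_0^{1,p}(\Omega)$ be a weak solution of~\eqref{dir} with $A(\cdot,Du)\in L^{p/(p-1)}(\Omega)$. Then
$\|u\|_{L^\infty(\Omega)}\le\sup_{\partial\Omega}|g|+C$,
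with $C$ depending only on $n,p,q,\Lambda,|\Omega|$, and $\|f\|_{L^\infty(\Omega)}$.
\end{lemma}

\begin{lemma}\label{trunc}
Assume~\eqref{assA}. For each $k\ge1$ there is a field $A_k$, equal to $A$ for $|z|\le k$, with the following properties. It satisfies~\eqref{assA} with $\Lambda$ replaced by a constant depending only on $n,p,q,\Lambda$. It also satisfies~\eqref{assA} with $q=p$, for a constant depending in addition on $k$.
\end{lemma}

The a priori estimate is stated in a model geometry. Let $\Phi\in C^{1}(\R^{n-1})$ satisfy $|D\Phi|\le1$, and set
\[
\rho(x):=x_n-\Phi(x'),\qquad G:=\{\rho>0\},\qquad G_r:=\overline G\cap B_r .
\]
The function $\rho$ is $\sqrt2$-Lipschitz. The choice $\Phi\equiv-5$, $g=0$ corresponds to the interior case.

\begin{proposition}\label{apriori}
Assume~\eqref{gap}, and let $A$ satisfy~\eqref{assA} for $x,y\in G_4$. Let $u$ be Lipschitz on $G_4$, solve $-\dive A(x,Du)=f$ in $G\cap B_4$, and equal $g$ on $\partial G\cap B_4$. If
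\[
\|u\|_{L^\infty(G_4)}+\|f\|_{L^\infty(G_4)}+\|g\|_{C^{1,\alpha}(\R^n)}+[D\Phi]_{C^{0,\alpha}(\R^{n-1})}\le K,
\]
then $\Lip(u;G_1)\le C$, with $C$ depending only on $n,p,q,\alpha,\Lambda,K$.
\end{proposition}

Let us deduce Theorem~\ref{main}. By the Minty--Browder theorem, problem~\eqref{dir} with $A_k$ in place of $A$ has a solution $u_k\in g+W_0^{1,p}(\Omega)$. It is bounded uniformly in $k$ by Lemma~\ref{linf}, and it belongs to $C^1(\overline\Omega)$ by~\cite{L88}.

Cover $\overline\Omega$ by finitely many balls $B_r(x_0)$, $r\le1$, such that in $B_{4r}(x_0)$ the set $\Omega$ agrees, after a rigid motion, with a set $G$ as above. Rigid motions and the rescaling $u\mapsto r^{-1}u(x_0+r\,\cdot)$ preserve~\eqref{assA}. Proposition~\ref{apriori} therefore gives $\|Du_k\|_{L^\infty(\Omega)}\le C_0$, with $C_0\ge1$ independent of $k$. For $k=C_0$, the function $u:=u_k$ solves~\eqref{dir}. Its $C^{1,\theta}$ estimate follows from~\cite{L88}, applied to this fixed field $A_k$.

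If $v\in g+W_0^{1,q}(\Omega)$ is another solution, then by~\eqref{growth} both equations can be tested with $u-v$, and~\eqref{mono} gives $v=u$. In the variational case, for every $v\in g+W_0^{1,1}(\Omega)$ we have
\[
\J(v;\Omega)-\J(u;\Omega)\ge\int_\Omega\big(A(x,Du)\cdot D(v-u)-f\,(v-u)\big)\,dx=0,
\]
and the inequality is strict unless $v=u$. It remains to prove Proposition~\ref{apriori}.

\subsection*{Step 2: A preliminary H\"older estimate}

The following lemma bounds the energy between two level sets by roughly the difference of the levels, in the manner of the truncation estimates of~\cite{BG}. The boundary datum and the term $A(x,0)$ produce an error, which we control by tilting the level sets.

\begin{lemma}\label{holder}
In the setting of Proposition~\ref{apriori}, suppose that $p>n$ and $0<\gamma<\frac{p-n}{p-1}$. Then $[u]_{C^{0,\gamma}(G_2)}\le C$, where $C$ depends also on $\gamma$.
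\end{lemma}

\begin{proof}
Let $v:=u-g$, extended by zero to a Lipschitz function on $B_4$, and put $\mathcal A:=A(\cdot,Du)$. Integrals involving $\mathcal A$ are taken over subsets of $G\cap B_4$. We first show that
\begin{equation}\label{flux}
\int_{G_3}|\mathcal A|\le C .
\end{equation}
By~\eqref{mono}, applied to $Du$ and $Dg+s\mathcal A/|\mathcal A|$, and by~\eqref{growth},
\begin{equation}\label{young}
s|\mathcal A|\le\mathcal A\cdot Dv+Cs^{q-1}(|Dv|+s)\qquad\text{for all }s\ge1 .
\end{equation}
Let $\eta\in C_c^\infty(B_4)$ satisfy $0\le\eta\le1$ and $\eta=1$ in $B_3$. Put $k:=qp/(p-1)$ and $N:=1+2k\|v\|_\infty\|D\eta\|_\infty$. Test the equation with $\eta^kv$ and use~\eqref{young} with $s=N/\eta$. Since $k\ge q$ and $k-q+1\ge k/p$, we get
\[
\int\eta^k\mathcal A\cdot Dv\le C+\frac N2\int\eta^{k-1}|\mathcal A|
\le C+\frac12\int\eta^k\mathcal A\cdot Dv+C\int\eta^{k/p}|Dv| .
\]
By~\eqref{coer} and Young's inequality, $\int\eta^k|Dv|^p$ and $\int\eta^k\mathcal A\cdot Dv$ are both at most $C$. Then~\eqref{young} with $s=1$ gives~\eqref{flux}.

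Now let $x,y\in B_2$ and $\tau:=v(x)-v(y)$. We must show that $\tau\le C|x-y|^\gamma$, so we may assume $\tau>2|x-y|$. Put $\varrho:=\min\{\rho_+,1\}$ and, for $\xi\in B_1$,
\[
v_\xi(z):=v(z)-\varrho(z)\,\xi\cdot(z-y),\qquad
E_\xi:=\{z\in G\cap B_3:0<v_\xi(z)-v(y)<\tau/2\}.
\]
The function $v_\xi$ vanishes outside $G$, and it satisfies $v_\xi(y)=v(y)$ and $v_\xi(x)\ge v(y)+\tau/2$. Let $T$ be the primitive of the characteristic function of $(v(y),v(y)+\tau/2)$ with $T(0)=0$, so that $|T|\le\tau/2$.

Test the equation with $\bar\eta\,T(v_\xi)$, where $\bar\eta\in C_c^\infty(B_3)$ is a cutoff equal to $1$ in $B_2$. By~\eqref{flux}, we find $\int_{E_\xi}\bar\eta\,\mathcal A\cdot Dv_\xi\le C\tau$. As $|Du-Dv_\xi|\le C$ in $G\cap B_4$, inequality~\eqref{coer} gives
\begin{equation}\label{level}
\int_{B_2}|DT(v_\xi)|^p\le C\tau+C|E_\xi| .
\end{equation}

For fixed $z$, the vectors $\xi$ with $z\in E_\xi$ lie in a slab of width $\tau/(2\varrho(z)|z-y|)$. Hence, for every $s\in(0,1)$,
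\[
\int_{B_1}|E_\xi|\,d\xi\le C\int_{G\cap B_3}\min\Big\{1,\frac{\tau}{\varrho(z)|z-y|}\Big\}dz
\le C\tau^s\int_{G\cap B_3}\frac{dz}{\varrho(z)^s|z'-y'|^s}\le C_s\tau^s .
\]
In the last inequality we integrated first in $z_n$ and then used $s<n-1$. Choose $\xi$ with $|E_\xi|\le C_s\tau^s$. Since $\tau\le C$, Morrey's inequality and~\eqref{level} yield
\[
(\tau/2)^p=|T(v_\xi(x))-T(v_\xi(y))|^p\le C_s|x-y|^{p-n}\tau^s .
\]
Thus $\tau\le C_s|x-y|^{\frac{p-n}{p-s}}$, and it suffices to take $s$ close to $1$.
\end{proof}

If $p\le n$, set $\gamma:=0$. If $p>n$, choose $\gamma$ in Lemma~\ref{holder} close to $\frac{p-n}{p-1}$. By~\eqref{gap}, in both cases we may arrange that
\begin{equation}\label{gamma}
(1-\gamma)(q-p)<\alpha\qquad\text{and}\qquad|u(x)-u(y)|\le C|x-y|^\gamma\quad\text{for }x\ne y\text{ in }G_2 .
\end{equation}
This is the only use of~\eqref{gap}.

\subsection*{Step 3: Rescaling and definition of the barrier}

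Put
\[
\hat p:=\min\{1,p-1\},\qquad\hat q:=\min\{1,q-1\},\qquad\nu:=\min\{\alpha,\hat q\},\qquad m:=\max\{2,p\}.
\]
By~\eqref{gamma} and the inequality $q-p<q-1$, we have $(1-\gamma)(q-p)<\nu$. We can therefore fix $\lambda,\sigma>0$ with
\[
\frac{q-p+\sigma}{\nu}<\lambda<\frac1{1-\gamma}.
\]
In particular $\sigma<\lambda$. Set
\[
\kappa_0:=\nu-\frac{q-p+\sigma}{\lambda}\in(0,1),\qquad\kappa:=\hat p\,\kappa_0,\qquad\beta:=\frac{\kappa}{3(m-1)} .
\]

Let $1\le r<r'\le2$ and $L:=\Lip(u;G_{r'})$. In Steps 3--5 we prove that, for some $L_0\ge1$ depending only on $n,p,q,\alpha,\Lambda,K$,
\begin{equation}\label{claim}
L\ge L_0\quad\text{and}\quad 4L^{-\sigma}\le r'-r\qquad\Longrightarrow\qquad\Lip(u;G_r)\le\frac L2 .
\end{equation}
Assume the two hypotheses in~\eqref{claim}. No constant $C$ below depends on $L$. Define
\[
R:=L^{-\sigma},\quad h:=L^{-\lambda},\quad\tu:=\frac uL,\quad\tg:=\frac gL,\quad\tf:=\frac f{L^{p-1}},\quad\tA(x,z):=\frac{A(x,Lz)}{L^{p-1}} .
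\]
Then $\Lip(\tu;G_{r'})=1$, $|\tf|\le K$, and $-\dive\tA(x,D\tu)=\tf$. For $|z|,|\zeta|\le4$, it follows from~\eqref{assA} and~\eqref{mono} that
\begin{align}
\big(\tA(x,z)-\tA(x,\zeta)\big)\cdot(z-\zeta)&\ge c_0|z-\zeta|^m,\label{n1}\\
|\tA(x,z)-\tA(y,z)|&\le CL^{q-p}|x-y|^\alpha,\label{n2}\\
|\partial_z\tA(x,z)|&\le C\big(|z|^{\hat p-1}+L^{q-p}|z|^{\hat q-1}\big),\label{n3}
\end{align}
with $c_0>0$ independent of $L$. Integrating~\eqref{n3} along a segment, we also obtain
\begin{equation}\label{n4}
|\tA(x,z)-\tA(x,\zeta)|\le C\big(|z-\zeta|^{\hat p}+L^{q-p}|z-\zeta|^{\hat q}\big).
\end{equation}
If $0<t\le h$, then $L\le t^{-1/\lambda}$, and so
\begin{equation}\label{small}
\frac tR\le\frac{L^{q-p}\,t^{\nu}}{R}\le t^{\kappa_0}\le t^\kappa\qquad\text{for }0<t\le h .
\end{equation}

Recall that $\sigma<\lambda$ and $\lambda(1-\gamma)<1$. Taking $L_0$ large and using~\eqref{gamma}, we ensure that
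\begin{equation}\label{L0}
\frac{8h}R\le\frac1{128},\qquad|D\tg|\le\frac1{128},\qquad(2h)^\beta\le\frac1{16},
\end{equation}
and that
\begin{equation}\label{start}
|\tu(x)-\tu(y)|\le\frac{|x-y|}{32}\qquad\text{for }x,y\in G_2\text{ with }|x-y|\ge\frac h2 .
\end{equation}

Given a center $x_0$ and $M\in\{\frac18,\frac12\}$, our barrier is $\psi_M(t)+t\chi(x)$, where
\[
\psi_M(t):=Mt-t^{1+\beta},\qquad\chi(x):=\frac{2|x-x_0|^2}{R^2}.
\]
In $\overline B_R(x_0)$ we have $0\le\chi\le2$ and $|D\chi|\le4/R$. For $0<t\le2h$ we have $M-\frac1{16}\le\psi_M(t)/t\le M$. The key property of the profile is that, for any given constant $C$ and for $L_0$ large in terms of it,
\begin{equation}\label{gain}
\tfrac12\psi_M(2t)+Ct^{1+2\beta}\le\psi_M(t)\qquad\text{for }0<t\le h .
\end{equation}
Indeed, $\psi_M(t)-\frac12\psi_M(2t)=(2^\beta-1)t^{1+\beta}$. We will use~\eqref{gain} for two values of $C$, neither of which depends on $L$.

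\subsection*{Step 4: The barrier at the boundary}

\begin{lemma}\label{bdry}
If $x_0\in G_{r'-2R}$ and $\rho(x_0)\le2h$, then $|\tu(x_0)-\tg(x_0)|\le\rho(x_0)/8$.
\end{lemma}

\begin{proof}
We prove the upper bound. The lower one follows on replacing $\tu,\tg,\tf$ by their opposites and $\tA(x,z)$ by $-\tA(x,-z)$. It suffices to show that, for each $t\in(0,2h]$,
\begin{equation}\label{Pt}
\tu-\tg\le\psi_{1/8}(t)+t\chi\qquad\text{on }\{\rho=t\}\cap\overline B_R(x_0).
\end{equation}

If $x\in\overline B_R(x_0)$ and $0\le\rho(x)\le2h$, then $x-\rho(x)e_n$ lies in $\partial G\cap B_{r'}$, where $\tu=\tg$. Hence
\begin{equation}\label{crude}
|\tu(x)-\tg(x)|\le2\rho(x).
\end{equation}
If moreover $\rho(x)\ge h$, then~\eqref{L0} and~\eqref{start} improve this bound to $\rho(x)/16$. So~\eqref{Pt} holds for $t\in[h,2h]$. We now take $t<h$, assume~\eqref{Pt} for $2t$, and prove it for $t$.

Let
\[
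W:=B_R(x_0)\cap\{0<\rho<2t\},\qquad\ell:=\tg+(M_t+\chi)\rho,\qquad M_t:=\frac{\psi_{1/8}(2t)}{2t}\in\Big[\frac1{16},\frac18\Big].
\]
The function $w:=\tu-\ell$ is nonpositive on $\partial W$. It vanishes where $\rho=0$. Where $\rho=2t$ we use the inductive hypothesis, and on $\partial B_R(x_0)$ we use~\eqref{crude} and $\chi=2$. Also, $W$ is disjoint from its translate by $2te_n$.

We have $D\ell=D\tg+(M_t+\chi)D\rho+\rho D\chi$, and $|\rho D\chi|\le8t/R$ in $W$. By~\eqref{L0}, on $W$ the gradient $D\ell$ takes values in the convex set $\{|z|\le4,\ z_n\ge\frac1{32}\}$. There,~\eqref{n3} gives $|\partial_z\tA|\le CL^{q-p}$. Furthermore, $|D\ell(x)-D\ell(y)|\le Ct^\alpha/R$ whenever $x,y\in W$ and $|x-y|\le2t$. Set
\[
Y:=\tA(\cdot,D\ell),\qquad X:=\tA(\cdot,D\tu)-Y .
\]
For such $x$ and $y$, estimates~\eqref{n2} and~\eqref{small} give
\[
|Y(x)-Y(y)|\le C\,\frac{L^{q-p}t^\alpha}R\le Ct^\kappa .
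\]
Moreover, $X\cdot Dw\ge c_0|Dw|^m$ by~\eqref{n1}, and $-\dive(X+Y)=\tf\le K$.

Lemma~\ref{thin}, applied with $e=2te_n$, $\omega=Ct^\kappa$, and $\vartheta=\beta$, gives $w\le Ct^{1+2\beta}$ in $W$. On $\{\rho=t\}\cap B_R(x_0)$ this means that
\[
\tu-\tg\le\tfrac12\psi_{1/8}(2t)+t\chi+Ct^{1+2\beta},
\]
and on $\{\rho=t\}\cap\partial B_R(x_0)$ the same inequality follows from~\eqref{crude}. By~\eqref{gain}, we obtain~\eqref{Pt}.
\end{proof}

\subsection*{Step 5: The barrier at the diagonal}

\begin{lemma}\label{diag}
If $x_0\in G_r$, $0<|e|\le h$, and $x_0+e\in\overline G$, then $\tu(x_0+e)-\tu(x_0)\le|e|/2$.
\end{lemma}

\begin{proof}
For $0<|e|\le h$, let $\Sigma_e:=\{x\in\overline B_R(x_0):x\in\overline G,\ x+e\in\overline G\}$. If $x\in\Sigma_e$, then both $x$ and $x+e$ lie in $G_{r'-2R}$. We show that, for every such $e$,
\begin{equation}\label{Pe}
\tu(x+e)-\tu(x)\le\psi_{1/2}(|e|)+|e|\chi(x)\qquad\text{for all }x\in\Sigma_e .
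\end{equation}
The lemma is the case $x=x_0$. If $|e|\ge h/2$, then~\eqref{Pe} follows from~\eqref{start}. We thus take $t:=|e|<h/2$, assume~\eqref{Pe} for $2e$, and prove it for $e$.

Let $W:=\{x\in B_R(x_0):x\in G,\ x+e\in G\}$, and define on $\Sigma_e$ the function
\[
w(x):=\tu(x+e)-\tu(x)-t\chi(x)-\frac12\psi_{1/2}(2t)-\frac{2t^2}R .
\]

First, $w\le0$ on $\Sigma_e\setminus W$, a set which contains $\partial W$. On $\partial B_R(x_0)$ this follows from $\chi=2$ and $\Lip(\tu;G_{r'})=1$. At the remaining points, one of $x$ and $x+e$ lies on $\partial G$, and the other has $\rho\le\sqrt2\,t$. Lemma~\ref{bdry} and~\eqref{L0} then give
\[
\tu(x+e)-\tu(x)\le\frac{\sqrt2\,t}8+\frac t{128}\le\frac t4\le\frac12\psi_{1/2}(2t).
\]

Secondly, the set $\{w>0\}\subset W$ is disjoint from its translate by $e$. Suppose that it contains both $x$ and $x+e$. Then $x\in\Sigma_{2e}$ and $\chi(x+e)\ge\chi(x)-4t/R$. Adding the inequalities $w(x)>0$ and $w(x+e)>0$, we find
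\[
\tu(x+2e)-\tu(x)>\psi_{1/2}(2t)+\frac{4t^2}R+t\chi(x)+t\chi(x+e)\ge\psi_{1/2}(2t)+2t\chi(x).
\]
This contradicts~\eqref{Pe} for $2e$.

Finally, for $x\in W$ put $\zeta(x):=D\tu(x+e)-tD\chi(x)$, so that $|\zeta|\le2$ and $Dw=\zeta-D\tu$. Define
\[
X(x):=\tA(x,\zeta(x))-\tA(x,D\tu(x)),\qquad Y(x):=\tA(x+e,D\tu(x+e))-\tA(x,\zeta(x)).
\]
By~\eqref{n1}, we have $X\cdot Dw\ge c_0|Dw|^m$. Subtracting the equation from its translate gives
\[
-\dive(X+Y)=\tf(\cdot+e)-\tf\le2K\qquad\text{in }W .
\]
By~\eqref{n2}, \eqref{n4}, and~\eqref{small}, after redefining $Y$ on a null set,
\[
|Y|\le C\Big(L^{q-p}t^\alpha+\Big(\frac tR\Big)^{\hat p}+L^{q-p}\Big(\frac tR\Big)^{\hat q}\Big)\le Ct^\kappa\qquad\text{in }W .
\]
Lemma~\ref{thin}, with $\omega=Ct^\kappa$ and $\vartheta=\beta$, shows that $w\le Ct^{1+2\beta}$ on $\Sigma_e$. By~\eqref{small}, we also have $t^2/R\le t^{1+\kappa}\le t^{1+2\beta}$. Inequality~\eqref{Pe} now follows from~\eqref{gain}.
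\end{proof}

Lemma~\ref{diag} and~\eqref{start} together give $\Lip(\tu;G_r)\le\frac12$, which proves~\eqref{claim}.

\subsection*{Step 6: Conclusion}

Write $\mathcal L(r):=\Lip(u;G_r)$, a bounded nondecreasing function on $[1,2]$. If one of the hypotheses in~\eqref{claim} fails, then $\mathcal L(r)\le\mathcal L(r')\le\max\{L_0,(4/(r'-r))^{1/\sigma}\}$. Hence, in every case,
\[
\mathcal L(r)\le\frac12\mathcal L(r')+\Big(\frac4{r'-r}\Big)^{1/\sigma}+L_0\qquad\text{for }1\le r<r'\le2 .
\]
The iteration lemma~\cite[Lemma~6.1]{Gi} gives $\mathcal L(1)\le C$. This proves Proposition~\ref{apriori}, and with it Theorem~\ref{main}.\qed

\section{Proof of Corollary~\ref{lav}}\label{sec:lav}

\noindent
We omit $\Omega$ from the notation. Let $H(t):=\sqrt{1+t^2}-1$. By the direct method, the functional $\F(v)+j\int H(v-w)$ has a minimizer $v_j$ in $g+W_0^{1,1}(\Omega)$, and
\[
\F(v_j)+j\int H(v_j-w)\le\F(w).
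\]
Therefore $(v_j)$ is bounded in $W^{1,p}(\Omega)$ and converges to $w$ in measure. It follows that $v_j\rightharpoonup w$ in $W^{1,p}(\Omega)$ and, by lower semicontinuity, that $\F(v_j)\to\F(w)$.

Let $v\in g+W_0^{1,1}(\Omega)$ have finite energy. Compare $v_j$ with $v_j+s(v-v_j)$, use the convexity of $\F$, divide by $s$, and let $s\searrow0$. The result is
\[
\F(v)-\F(v_j)+j\int H'(v_j-w)(v-v_j)\ge0 .
\]
Thus $v_j$ minimizes $\J$ for the bounded right-hand side $f_j:=-jH'(v_j-w)$. By Theorem~\ref{main}, it belongs to $C^1(\overline\Omega)$.\qed

\section{Proof of Theorem~\ref{int}}\label{sec:int}

\noindent
We may take $x_0=0$. Put $M:=\|u\|_{L^\infty(B_{2r})}+1$.

\subsection*{Step 1: Approximation in energy}

Let $\eta$ be smooth, with $0\le\eta\le1$, $\eta=0$ in $B_r$, and $\eta=1$ near $\partial B_{2r}$. The function $w:=(1-\eta^q)u$ lies in $W_0^{1,1}(B_{2r})$. Where $\eta>0$, its gradient is the convex combination
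\[
Dw=(1-\eta^q)Du+\eta^q\Big(-\frac{q\,u\,D\eta}{\eta}\Big).
\]
Hence $F(x,Dw)\le(1-\eta^q)F(x,Du)+C(1+M|D\eta|)^q$, and $w$ has finite energy.

Let $v_j$ be given by Corollary~\ref{lav} in $B_{2r}$, with zero boundary datum. Lower semicontinuity on $B_{2r}\setminus\overline B_r$ shows that $\limsup_j\F(v_j;B_r)\le\F(u;B_r)$. Truncating $v_j$ at the levels $\pm M$ raises its energy by at most $C|\{|v_j|>M\}|$, which tends to zero. The truncations are Lipschitz, so by dominated convergence they can be mollified with an arbitrarily small change of energy. We obtain $g_j\in C_c^\infty(\R^n)$ such that
\[
|g_j|\le M,\qquad g_j\rightharpoonup u\ \text{ in }W^{1,p}(B_r),\qquad\limsup_j\J(g_j;B_r)\le\J(u;B_r).
\]

\subsection*{Step 2: Conclusion}

Let $u_j\in C^1(\overline B_r)$ be the solution in $B_r$ with datum $g_j$, given by Theorem~\ref{main}. Lemma~\ref{linf} yields $|u_j|\le M+C$. The interior case of Proposition~\ref{apriori}, rescaled, then gives $\Lip(u_j;B_{r/4})\le C$, with $C$ as in the statement.

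Since $\J(u_j;B_r)\le\J(g_j;B_r)$, a subsequence of $(u_j)$ converges weakly in $W^{1,p}(B_r)$ to some $\bar u\in u+W_0^{1,p}(B_r)$ with $\J(\bar u;B_r)\le\J(u;B_r)$. By strict convexity, $\bar u=u$. Hence $\Lip(u;B_{r/4})\le C$.

Being a Lipschitz minimizer, $u$ solves $-\dive A_k(x,Du)=f$ in $B_{r/4}$ for $k$ large, with $A_k$ as in Lemma~\ref{trunc}. Its gradient is therefore locally H\"older continuous by~\cite{L91}.\qed

\begin{remark}\label{bdd}
Local minimizers are locally bounded if $p\ge n$ or $q<np/(n-p)$, and so in particular under~\eqref{DMrange}. This is classical; see for instance~\cite{FS}. In our setting, one compares $u$ with $u-\eta^q(u-k)_+$ for a cutoff $\eta$ and uses convexity as in Step~1. This gives
\[
\int_{\{u>k\}}\eta^q|Du|^p\le C\int_{\{u>k\}\cap\operatorname{supp}\eta}\Big(1+\big(1+|D\eta|^q\big)(u-k)^q\Big),
\]
and similarly for $-u$. De Giorgi's iteration applies because $q$ is below the Sobolev exponent.
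\end{remark}

\section{Proof of Proposition~\ref{sharp}}\label{sec:sharp}

\noindent
For $0<d<k$ there is a Cantor set $E$ in the unit ball of $\R^k$ carrying a probability measure $\mathfrak m$ such that $\mathfrak m(B_t(y))\le Ct^d$ and $|\{\delta<t\}|\le Ct^{k-d}$ for $t\le1$, where $\delta:=\dist(\cdot,E)$. In particular, $\delta^{-s}$ is locally integrable for $s<k-d$.

Fix a smooth nondecreasing function $\Theta$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Let $\xi$ be uniformly distributed in the ball of radius $\frac12$ of $\R^{n-1}$. In each of the two cases below we define a coefficient $a$, a function $w_0$, probability measures $\pi_t$ on $\R^{n-1}$, and a weight $\varpi$.

\smallskip
\emph{The case $p<n$.} Take $k=n-1$ and $0<d<n-p$ with $n-d+\alpha<q$. Set
\[
a(x):=\big(|x_n|-\delta(x')\big)_+^\alpha,\qquad w_0(x):=\Theta\Big(\frac{x_n}{\delta(x')}\Big),\qquad\varpi(t):=|t|^{-(n-1-d+\alpha)} .
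\]
The function $w_0$ extends to a locally Lipschitz function outside $E\times\{0\}$, an $\mathcal H^{n-1}$-null set. Its gradient is bounded by $C/\delta$ and vanishes where $|x_n|>\delta$. Since $\delta^{1-p}$ is locally integrable, $w_0\in W^{1,p}_{\rm loc}(\R^n)$.

Let $\pi_t$ be the law of $y+|t|\xi$, where $y$ has law $\mathfrak m$ and is independent of $\xi$. Its density is at most $C|t|^{d-n+1}$, and $a(\cdot,t)\ge(|t|/2)^\alpha$ on its support.

\smallskip
\emph{The case $p\ge n$.} Take $k=1$ and $d$ with $\frac{n-1+\alpha}{q-1}<1-d<\frac{n-1}{p-1}$. Set
\[
a(x):=\big(\delta(x_n)-|x'|\big)_+^\alpha,\qquad w_0(x):=\int\Theta\Big(\frac{x_n-y}{|x'|}\Big)d\mathfrak m(y),\qquad\varpi(t):=\delta(t)^{-(n-1+\alpha)} .
\]
The function $w_0$ extends continuously to the axis $\{x'=0\}$ and is smooth away from it. Its gradient is bounded by $C|x'|^{d-1}$ and vanishes where $\delta(x_n)>|x'|$. Since $|x'|^{-(1-d)(p-1)}$ is locally integrable in $\R^{n-1}$, again $w_0\in W^{1,p}_{\rm loc}(\R^n)$.

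Let $\pi_t$ be the law of $\delta(t)\xi$. Its density is at most $C\delta(t)^{1-n}$, and $a(\cdot,t)\ge(\delta(t)/2)^\alpha$ on its support.

\smallskip
In both cases $aDw_0=0$, and
\begin{equation}\label{pi}
d\pi_t\le C\varpi(t)\,a(x',t)\,dx'\quad\text{for a.e.\ }t\in[-7,7],\qquad\varpi^{\frac1{q-1}}\in L^1(-7,7).
\end{equation}
Moreover, on $\{a>0\}\setminus B_4$ we have $|x_n|>2$ and $w_0=\Theta(x_n)$.

Let $\Omega:=B_6$ and $g:=N\Theta(x_n)$, with $N$ large. Let $\eta\in C_c^\infty(B_5)$ equal $1$ on $B_4$. The competitor $w:=g+\eta(Nw_0-g)$ satisfies $aDw=0$. Hence the minimizer $u$ has $\F(u;\Omega)\le CN^p$, and $0\le u\le N$ by truncation.

Now let $v\in g+W_0^{1,1}(\Omega)$ be Lipschitz in $B_4$. Extend it by $g$ outside $\Omega$, and put $I(t):=\int v(x',t)\,d\pi_t(x')$. This is an average of $v$ along a family of $1$-Lipschitz graphs over the $x_n$-axis. For $|t|\le2$ these graphs stay in $B_4$, and for $|t|\ge\frac32$ the densities of $\pi_t$ are bounded. Therefore $I$ is absolutely continuous and, by~\eqref{pi},
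\[
|I'(t)|\le2\int|Dv(x',t)|\,d\pi_t\le C\Big(\varpi(t)\int a(x',t)|Dv(x',t)|^q\,dx'\Big)^{1/q}.
\]
Outside $\Omega$ we have $aDv=0$. Hence H\"older's inequality and~\eqref{pi} give
\[
N=I(7)-I(-7)\le C\,\F(v;\Omega)^{1/q}.
\]
As $q>p$, for $N$ large this yields $\F(v;\Omega)\ge\F(u;\Omega)+1$ for every such $v$. In particular, $u$ is not Lipschitz in $B_4$.\qed

\appendix

\section{Proof of Lemma~\ref{linf}}\label{app:inf}

\noindent
For $k\ge\sup_{\partial\Omega}|g|$, test the equation with $\phi:=(u-k)_+\in W_0^{1,p}(\Omega)$, and put $V:=|\{u>k\}|$. By~\eqref{coer} with $\zeta=0$ and Poincar\'e's inequality,
\[
\int|D\phi|^p\le CV+C\int\phi\le CV+C\int|D\phi| .
\]
Young's inequality gives $\int|D\phi|^p\le CV$, and hence $\int|D\phi|\le CV$. By the Sobolev inequality, $\int\phi\le CV^{1+1/n}$. The upper bound now follows from~\eqref{stamp}, and the lower bound is obtained in the same way.\qed

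\section{Proof of Lemma~\ref{trunc}}\label{app:trunc}

\noindent
Let $\eta_1,\eta_2:[0,\infty)\to[0,1]$ be smooth. We require that $\eta_1=1$ on $[0,2]$ and $\eta_1=0$ on $[3,\infty)$, and that $\eta_2$ be nondecreasing with $\eta_2=0$ on $[0,1]$ and $\eta_2=1$ on $[2,\infty)$. For $N\ge1$, define
\[
A_k(x,z):=\eta_1\Big(\frac{|z|}k\Big)A(x,z)+Nk^{q-p}\,\eta_2\Big(\frac{|z|}k\Big)|z|^{p-2}z .
\]
As a quadratic form, the Jacobian of the second summand is at least
\[
N\min\{1,p-1\}\,k^{q-p}\,\eta_2\Big(\frac{|z|}k\Big)|z|^{p-2}\,\mathrm{Id}.
\]
The Jacobian of the first summand is $\eta_1\partial_zA$ plus a term supported in $\{2k\le|z|\le3k\}$, where $\eta_2=1$. By~\eqref{growth}, this term is bounded by $Ck^{q-2}$. Taking $N$ large in terms of $n,p,q,\Lambda$, we obtain the first line of~\eqref{assA} uniformly in $k$.

The second line holds uniformly in $k$ because $k^{q-p}|z|^{p-2}\le|z|^{q-2}$ for $|z|\ge k$. The third line is inherited from $A$. Finally, for $|z|\ge3k$ the field $A_k$ is a constant multiple of $|z|^{p-2}z$. Thus~\eqref{assA} also holds with $q=p$ and a constant depending on $k$.\qed

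\end{document}
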